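\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb{R}}
\def\C{\mathcal{C}}
\def\G{\mathcal{G}}
\def\Z{\mathcal{Z}}
\def\Nf{\mathcal{N}}
\def\Reg{\mathcal{R}}
\def\Sing{\mathcal{S}}
\def\W{\mathcal{W}}
\def\D{\mathcal{D}}
\def\m{\mathfrak{m}}
\def\bv{\mathbf{v}}
\def\bu{\mathbf{u}}
\def\bw{\mathbf{w}}
\def\bh{\mathbf{h}}
\def\bc{\mathbf{c}}
\def\bff{\mathbf{f}}
\def\bU{\mathbf{U}}
\def\eps{\varepsilon}
\def\dn{\partial^a_\nu}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\de}{\,\mathrm{d}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Free boundaries of fractional segregation problems]{Unique continuation and free boundary regularity for strongly competing systems involving fractional laplacians}
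\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the limits, as $\beta\to+\infty$, of bounded non negative solutions to
\[
(-\Delta)^{s}u_i=f_i(u_i)-\beta u_i\sum_{j\neq i}a_{ij}u_j^2,\qquad i=1,\dots,k,
\]
for every $s\in(0,1)$ and without any minimality assumption. We prove that a nontrivial limit vanishes at each point with order strictly less than $2s$. Its nodal set has locally finite $(N-1)$-dimensional measure. Outside a closed set of dimension at most $N-2$, it is a hypersurface which separates two different components and across which a reflection law holds. This hypersurface is real analytic as soon as the $f_i$ are of class $\C^2$.
\end{abstract}
\maketitle

\section{Introduction}

Densities which diffuse and repel each other occupy disjoint regions when the repulsion becomes infinitely strong. This paper describes the interface between those regions when the diffusion is nonlocal. The model is
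\begin{equation}\label{eq:sys}
(-\Delta)^{s}u_i=f_{i,\beta}(u_i)-\beta u_i\sum_{j\neq i}a_{ij}u_j^2,\qquad u_i\geq0,\qquad i=1,\dots,k,
\end{equation}
with $s\in(0,1)$, $a_{ij}=a_{ji}>0$ and $\beta\to+\infty$. The choice $f_{i,\beta}(u)=\omega_iu^3+\lambda_{i,\beta}u$ gives the fractional Gross-Pitaevskii system.

For $s=1$ the theory is well developed. Bounded solutions are uniformly H\"older continuous \cite{nttv}. The nodal set of their limits is a regular hypersurface outside a set of codimension two \cite{cl,tt}, and the same component cannot lie on both sides of it \cite{dwz}. Minimality is not required, so that the theory also covers excited states.

The fractional case was opened by Terracini, Verzini and Zilio. For $s=1/2$ they proved uniform $\C^{0,\alpha}$ bounds for every $\alpha<1/2$, and the $\C^{0,1/2}$ regularity of the limits \cite{tvz1}. H\"older estimates for general $s$ are in \cite{tvz2,tz}. Less is known about the regularity of the nodal set, which is one of the questions listed in \cite{tvz1}. The closest result is due to De Silva and Terracini \cite{dt}. When $s=1/2$, $f_i\equiv0$ and the segregated configuration \emph{minimizes the energy}, they show that the nodal set is $\C^{1,\alpha}$ outside a set of dimension $N-2$. They also prove a flatness theorem for viscosity solutions with two components. For general limits, to our knowledge, it was not even known whether the nodal set has empty interior.

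We settle these questions for arbitrary limits of \eqref{eq:sys}. Let $N\geq2$ (the case $N=1$ follows by adding a variable), and set
\[
a:=1-2s,\qquad L_av:=\div(y^a\nabla v),\qquad \dn v:=-\lim_{y\to0^+}y^a\partial_yv .
\]
By the extension of \cite{cs}, the local form of \eqref{eq:sys} is, up to constants,
\[
\begin{cases}
L_av_i=0,\quad v_i\geq0&\text{in }B_1^+\subset\R^{N+1}_+,\\
\dn v_i=f_{i,\beta}(v_i)-\beta v_i\sum_{j\neq i}a_{ij}v_j^2&\text{on }B_1':=B_1\cap\{y=0\}.
\end{cases}\eqno (P)_\beta
\]
We assume that $f_{i,\beta}(0)=0$ and that the $f_{i,\beta}$ are Lipschitz continuous on bounded sets, uniformly in $\beta$. Consider a uniformly bounded sequence of weak solutions with $\beta\to+\infty$. By \cite{tvz2}, along a subsequence $f_{i,\beta}\to f_i$ and the solutions converge locally uniformly. We call their limit $\bv$ a \emph{limiting profile}, and we write
\[
\bu:=\bv(\cdot,0),\qquad \Z:=\{x\in B_1':\bu(x)=0\}.
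\]

\begin{theorem}[Unique continuation]\label{thm:ucp}
Let $\bv$ be a limiting profile with $\bu\not\equiv0$. For every $x_0\in B_1'$ there exists $\gamma<2s$ such that
\[
\sup_{|x-x_0|<r}|\bu(x)|\geq r^{\gamma}\qquad\text{for all small }r.
\]
Moreover $\Z$ has zero Lebesgue measure.
\end{theorem}

\begin{theorem}[Structure of the nodal set]\label{thm:main}
Let $\bv$ be a limiting profile with $\bu\not\equiv0$. Then $\Z$ has locally finite $\mathcal H^{N-1}$ measure, and it is the disjoint union of two sets $\Reg$ and $\Sing$ with the following properties.
\begin{enumerate}
\item $\Sing$ is relatively closed and has Hausdorff dimension at most $N-2$. It is locally finite if $N=2$.
\item Near each $z\in\Reg$, the set $\Z$ is a $\C^{1,s}$ hypersurface which separates the positivity sets of two different components $u_i$, $u_j$, and the other traces vanish identically. If $e$ is the unit normal at $z$ pointing into $\{u_i>0\}$, then
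\[
\lim_{h\to0^+}\frac{u_i(z+he)}{h^s}=\lim_{h\to0^+}\frac{u_j(z-he)}{h^s}\in(0,+\infty).
\]
\item If the $f_i$ are of class $\C^2$, then $\Reg$ is real analytic.
\end{enumerate}
\end{theorem}

The bound $N-2$ is attained for every $s$ and $N$, see Remark \ref{rem:example}. Applying the two theorems to the extensions of solutions of \eqref{eq:sys}, along chains of balls, we obtain their nonlocal version.

\begin{corollary}
Let $\Omega\subset\R^N$ be open and connected. Let $\bu_\beta\in H^s(\R^N;\R^k)$ be non negative, uniformly bounded, and solve \eqref{eq:sys} in $\Omega$. Then any limit of $\bu_\beta$ as $\beta\to+\infty$ either vanishes identically in $\Omega$, or satisfies there the conclusions of Theorems \ref{thm:ucp} and \ref{thm:main}.
\end{corollary}

The main obstacle has no counterpart for $s=1$. The function $y^{2s}$ is positive, $L_a$-harmonic and has zero trace. Hence the Almgren formula, which controls $\bv$, gives no information on $\bu$ at points where $\bv$ blows up to a multiple of $y^{2s}$. Minimizers have no such points, because $y^{2s}$ is not minimizing. For general limits there is no competitor to use, and profiles of bounded frequency can carry arbitrarily fine patterns of phases (Remark \ref{rem:example}).

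We exclude these points as follows. We subtract from $\bv$ its whole part with vanishing trace, and prove a monotonicity formula for the remainder. This formula bounds $\int|\bu|$ on a ball by $\int|\bu|^2$ on a slightly larger one, and an iteration forces $\bu\equiv0$. The formula is modelled on that of Weiss \cite{weiss}. Monotonicity formulae for the difference between a solution and its leading part appear, for instance, in \cite{fs}.

For $s>1/2$ we must also exclude self-segregation, which was left open in \cite{tvz2,tz}. Our improvement of flatness follows the scheme of \cite{dr,dss,dt}, with the Harnack inequality replaced by the half-relaxed limits of \cite{bp}. Analyticity combines the partial hodograph transform \cite{kn} with the parameter trick of Angenent \cite{ang}, which was used for thin obstacles in \cite{krs}. As for water waves with vorticity \cite{ce}, the nonlinearity need not be analytic. For the related one-phase problem, $\C^\infty$ regularity is proved in \cite{ds,brw,lyu}.

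We do not treat sign-changing solutions. When $s=1/2$, the function $\mathrm{Re}\,(x_N+\mathrm{i}y)^{3/2}$ satisfies the limiting equations and the domain variation formula, but its trace vanishes on a half space. Thus Theorem \ref{thm:ucp} cannot follow from those identities without the sign condition.

\tableofcontents

\subsection{Notation}
We write $X=(x,y)$ and $x=(x',t)\in\R^{N-1}\times\R$, and we identify $\R^N$ with $\{y=0\}$. The half ball $B_r^+(x_0)$ has spherical boundary $\partial^+B_r^+(x_0)$ and flat boundary $B_r'(x_0)$. Local statements are understood up to the flat boundary. The energy space with weight $y^a$ is $H^{1,a}$. The trace of $v_i$ is $u_i$. Polar coordinates in the $(t,y)$ plane are $(\rho,\theta)$, with $\theta\in[0,\pi]$, and $\Sigma:=\{\rho=0\}$. Constants may depend on $N$, $s$, $k$ and $a_{ij}$.

\section{An Almgren type monotonicity formula}\label{sec:almgren}

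In this section we collect the tools for the blow up analysis. They are adapted from \cite{tvz1,tvz2}, and the sign condition makes them simpler.

\subsection{Linear estimates}
We use the following known facts.
\begin{itemize}
\item[(E1)] Let $b>-1$, $\alpha\in(0,1)$, and let $\kappa$ be smooth and positive on $\overline{B_1^+}$. Energy solutions of $\div(y^b\kappa\nabla w)=\div(y^bY)+y^bY^0$ in $B_1^+$, with the natural boundary condition on $B_1'$, satisfy
\[
\|w\|_{\C^{1,\alpha}(B^+_{1/2})}\leq C\big(\|w\|_{L^2(B_1^+,y^b)}+\|Y\|_{\C^{0,\alpha}}+\|Y^0\|_{L^\infty}\big).
\]
If $Y$ and $Y^0$ vanish, all derivatives are so estimated \cite[Theorems 1.1, 2.1]{ttv}. In particular, if $L_aw=0$, then $w$ is smooth where $\dn w=0$ (take $b=a$), and $w/y^{2s}$ is smooth where the trace vanishes (take $b=2-a$, see \cite{stv}).
\item[(E2)] Solutions of $L_aw=0$, $\dn w=Vw+g$, with $V,g$ bounded, satisfy local H\"older estimates. The Harnack inequality holds if $w\geq0$ and $g=0$. If $\dn w$ is H\"older continuous, then $y^a\partial_yw$ is continuous up to $y=0$. If $w\geq0$ and only $\dn w\leq Cw$, then $w$ is locally bounded in terms of $(\int y^aw^p)^{1/p}$, for any $p>0$. See \cite{fks,cabs,jlx}.
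\item[(E3)] (Hopf lemma, \cite{cabs}.) If $w>0$ and $L_aw\leq0$ in $B_1^+$, then $w\geq cy^{2s}$ in $B_{1/2}^+$ for some $c>0$. If $L_aw=0$, one can take for $c$ a universal multiple of $w(0,1/2)$.
\end{itemize}

\subsection{Compactness and monotonicity}

\begin{definition}
For $0\leq\beta<\infty$, we denote by $\G_\beta(R,L)$ the set of locally bounded weak solutions of $(P)_\beta$ in $B_R^+$ whose reaction terms are $L$-Lipschitz and vanish at $0$. The set $\G_\infty(R,L)$ consists of the locally uniform limits of sequences $\bv_n\in\G_{\beta_n}(R,L_n)$ with $\beta_n\to\infty$ and $\limsup L_n\leq L$. An \emph{entire profile} is a nontrivial function which belongs to $\G_\infty(R,0)$ for every $R$.
\end{definition}

After truncating the reaction terms, every limiting profile lies in some $\G_\infty(1,L)$. Passing from $\bv$ to $\bv(x_0+r\,\cdot)/A$ changes $(\beta,L)$ into $(\beta A^2r^{2s},Lr^{2s})$. We set $\bff:=(f_i(u_i))_i$ and
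\[
F:=\sum_i\int_0^{u_i}f_i,\qquad G:=\beta\sum_{i<j}a_{ij}u_i^2u_j^2,\qquad \mu_i:=\beta u_i\sum_{j\neq i}a_{ij}u_j^2 ,
\]
with the convention that $G=0$ if $\beta=\infty$.

\begin{lemma}\label{lem:compact}
There exists $\alpha_0>0$ with the following property. Let $\bv_n\in\G_{\beta_n}(R,L_n)$ be locally uniformly bounded, with $L_n\to L$ and $\beta_n\to\infty$ (possibly $\beta_n=\infty$). Then $\bv_n$ is bounded in $\C^{0,\alpha_0}_\loc$. A subsequence converges locally uniformly and strongly in $H^{1,a}_\loc$ to some $\bv\in\G_\infty(R,L)$, and $G_n\to0$ in $L^1_\loc$. Moreover $u_iu_j=0$ for $i\neq j$ and, in the weak sense,
\[
\dn v_i\leq f_i(u_i),\quad\text{with equality in }\{u_i>0\},\qquad u_i\,\dn v_i=u_if_i(u_i).
\]
Finally, for every $\beta\leq\infty$, the elements of $\G_\beta(R,L)$ satisfy
\begin{equation}\label{eq:dv}
\int y^a\Big[\Big(\div\xi+a\frac{\xi_{N+1}}{y}\Big)|\nabla\bv|^2-2\sum_i\nabla v_i\cdot D\xi\,\nabla v_i\Big]+\int_{\R^N}(G-2F)\div_x\xi=0
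\end{equation}
for $\xi=\chi\cdot(X-x_0)$ and for $\xi=\chi e_N$, where $\chi\in\C_0^\infty(B_R)$ and $x_0\in\R^N$.
\end{lemma}

\begin{proof}
For finite $\beta_n$, the H\"older bound and the compactness are \cite[Theorem 1.1]{tvz2}. The general case follows by a diagonal argument. Testing the equation with a cutoff function shows that $\mu_{i,n}$ is bounded in $L^1_\loc$. Hence $u_iu_j=0$, and
\[
\beta_nu_{i,n}^2u_{j,n}^2\leq C\min(u_{i,n},u_{j,n})(\mu_{i,n}+\mu_{j,n})\to0\quad\text{in }L^1_\loc .
\]
Thus $u_{i,n}\mu_{i,n}\to0$, which gives the limiting equations.

For finite $\beta$, (E2) and difference quotients show that $\nabla_x\bv$ and $y^a\partial_y\bv$ are continuous up to $y=0$. Then \eqref{eq:dv} follows by multiplying the $i$-th equation by $\xi\cdot\nabla v_i$, integrating by parts and summing. It passes to the limit by strong convergence.
\end{proof}

For balls centered at $x_0$, let us introduce the bilinear form
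\[
Q_r(\bv,\bw):=r\int_{\partial^+B_r^+}y^a(\nabla\bv\cdot\nabla\bw-2\,\partial_r\bv\cdot\partial_r\bw)-(N-2s)\int_{B_r^+}y^a\nabla\bv\cdot\nabla\bw .
\]
Radial cutoffs in \eqref{eq:dv} give the Pohozaev identity
\begin{equation}\label{eq:poho}
Q_r(\bv,\bv)=N\int_{B_r'}(G-2F)-r\int_{\partial B_r'}(G-2F)\qquad\text{for a.e. }r.
\end{equation}
For $\bv\not\equiv0$ we set $H:=\sum_iH_i>0$ and $\Nf:=E/H$, where
\[
H_i(x_0,r):=\frac1{r^{N+a}}\int_{\partial^+B_r^+}y^av_i^2,\qquad
E(x_0,r):=\frac1{r^{N-2s}}\Big(\int_{B_r^+}y^a|\nabla\bv|^2+\int_{B_r'}G\Big).
\]

\begin{lemma}\label{lem:doubling}
Let $v\geq0$ satisfy $L_av=0$ in $B_4^+$ and $\dn v\leq v$ on $B_4'$. For $1<R<4$,
\[
\sup_{B_R^+}v^2\leq C(R)\,v(0,1)^2\leq C'(R)\int_{\partial^+B_1^+}y^av^2 .
\]
\end{lemma}

\begin{proof}
The interior Harnack inequality gives the second bound. Along chains of balls it also gives $v\leq Cy^{-K}v(0,1)$ in $B^+_{(R+4)/2}$, for some $K$. It remains to apply the last statement of (E2) with $a-Kp>-1$.
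\end{proof}

\begin{theorem}\label{thm:almgren}
Let $\bv\in\G_\beta(R,L)$ be nontrivial, $\beta\leq\infty$. As long as $B_{4r}(x_0)\subset B_R$ and $Lr^{2s}\leq1$, the function $\Nf(x_0,r)+CLr^{2s}$ is non decreasing. If $\beta=\infty$, then
\begin{equation}\label{eq:logH}
\Big|r\frac{\de}{\de r}\log H-2\Nf\Big|\leq CLr^{2s}.
\end{equation}
If moreover $L=0$ and $\Nf(x_0,\cdot)\equiv\gamma$, then $\bv$ is $\gamma$-homogeneous about $x_0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:doubling} and the Caccioppoli inequality, $|\bv|^2\leq CH$ in $B^+_{2r}(x_0)$ and $E\leq CH$. Testing the equations with $\bv$, we find
\[
I:=\frac r2H'=r^{2s-N}\int_{\partial^+B_r^+}y^a\bv\cdot\partial_r\bv=E+r^{2s-N}\int_{B_r'}G+O(Lr^{2s})H .
\]
This gives \eqref{eq:logH}, and also $I(I-E)\geq-CLr^{2s}H^2$. By \eqref{eq:poho} and the Cauchy-Schwarz inequality,
\[
rE'=2r^{2s-N}\Big(r\int_{\partial^+B_r^+}y^a|\partial_r\bv|^2+s\int_{B_r'}G\Big)+O(Lr^{2s})H\geq\frac{2I^2}H-CLr^{2s}H .
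\]
Hence $r\Nf'\geq2I(I-E)/H^2-CLr^{2s}\geq-CLr^{2s}$. In the last case of the statement the Cauchy-Schwarz inequality is an equality, so that $r\partial_r\bv=\gamma\bv$.
\end{proof}

Let $\beta=\infty$. Then $\gamma(x_0):=\Nf(x_0,0^+)$ exists, and it is upper semicontinuous jointly in $x_0$ and $\bv$. By Lemmas \ref{lem:compact} and \ref{lem:doubling}, the functions
\[
\bv_{x_0,r}:=\bv(x_0+r\,\cdot)/\sqrt{H(x_0,r)}
\]
converge along subsequences as $r\to0$. Their limits, the \emph{blow ups} at $x_0$, are entire profiles, homogeneous of degree $\gamma(x_0)$. If $x_0\in\Z$ they vanish at the origin, so that $\gamma(x_0)>0$.

\begin{lemma}\label{lem:cones}
Let $\bw$ be a $\gamma$-homogeneous entire profile.
\begin{enumerate}
\item We have $\gamma\leq2s$. A nontrivial component has zero trace if and only if $\gamma=2s$.
\item We have $\Nf_\bw(x,r)\leq\gamma$ for all $x$ and $r$. If $\Nf_\bw(x,0^+)=\gamma$, then $\bw$ is invariant under translations in the direction $x$.
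\end{enumerate}
\end{lemma}

\begin{proof}
The bound $\gamma\leq2s$ follows from (E3). If $w_i\not\equiv0$ has zero trace, (E1) gives $\gamma\geq2s$. Conversely, the Poisson kernel of $L_a$ is $cy^{2s}|X|^{-N-2s}$, and by the maximum principle $w_i$ lies above the Poisson integral of its trace. So the trace is integrable against $(1+|x|)^{-N-2s}$, and it must vanish if $\gamma=2s$.

Since $H_\bw(x,r)\leq Cr^{2\gamma}$ for large $r$, Theorem \ref{thm:almgren} gives $\Nf_\bw(x,r)\leq\gamma$. In case of equality at $0^+$, $\bw$ is $\gamma$-homogeneous about both $0$ and $x$.
\end{proof}

\section{Unique continuation}\label{sec:ucp}

Theorem \ref{thm:ucp} will follow from the next result, which is the core of the paper.

\begin{proposition}\label{prp:degenerate}
Let $\bv\in\G_\infty(1,L)$ be nontrivial. If $\gamma(x_0)=2s$, then $\bu\equiv0$ near $x_0$.
\end{proposition}

We take $x_0=0$ and discard the components $v_i$ which vanish identically. Theorem \ref{thm:almgren} gives $H(0,r)\leq Cr^{4s}$. By Lemma \ref{lem:cones} all the blow ups have zero trace, so that $\bu(x)=o(|x|^{2s})$. Now we replace $\bv$ by $r^{-2s}\bv(r\,\cdot)$ with $r$ small. By Lemma \ref{lem:doubling} and (E3) we may then assume that, in $\overline{B_2^+}$,
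\begin{equation}\label{eq:norm}
2c_0y^{2s}\leq v_i\leq C_0|X|^{2s},\qquad|\bu|\leq\eps,\qquad L\leq\eps .
\end{equation}
Here $\eps$ is as small as we like, and $c_0,C_0>0$ do not depend on it. The constants of this section may depend on $c_0$ and $C_0$.

\begin{lemma}\label{lem:key}
There exist $C$ and $\ell$ such that, if $\eps$ is small,
\[
\int_{B'_{\bar r}}|\bu|\leq\frac{C}{(R-\bar r)^{\ell+1}}\int_{B_R'}|\bu|^2\qquad\text{for all }\tfrac12\leq\bar r<R\leq1 .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: decomposition.} Let $\chi\in\C_0^\infty(B'_{3/2})$, with $0\leq\chi\leq1$ and $\chi=1$ on $B_R'$. No constant will depend on $\chi$. Let $\bw$ be the Poisson integral of $\chi\bu$, and $\bh:=\bv-\bw$. By Young's inequality,
\begin{equation}\label{eq:young}
\int_{B_1^+}y^a|\bw|^2\leq C\int_{\R^N}|\chi\bu|^2 .
\end{equation}
On $\partial^+B_2^+$ we have $w_i\leq C\eps y^{2s}$, and the trace of $h_i$ is non negative. The maximum principle gives $h_i\geq c_0y^{2s}$ in $B_2^+$, and in particular $0\leq w_i\leq v_i$. Since $\bh$ vanishes on $B_R'$, the function $\bc:=-\dn\bh$ is smooth there. We claim that
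\begin{equation}\label{eq:c}
c_i\geq2sc_0,\qquad|\nabla c_i(x)|\leq\frac{C}{R-|x|}\,c_i(x)\qquad\text{in }B_R'.
\end{equation}
The first bound is clear. For the second, let $d=R-|x|$. Lemma \ref{lem:doubling} and (E1), applied in $B_d^+(x)$, give $c_i(x)+d|\nabla c_i(x)|\leq Cd^{-2s}h_i(x,d/2)$. By (E3), the right hand side is at most $Cc_i(x)$.

\textbf{Step 2: identities for $\bw$.} For $0<r<R$ let
\[
D:=\int_{B_r^+}y^a|\nabla\bw|^2,\qquad P:=\int_{B_r'}(F+\bc\cdot\bu),\qquad S:=\int_{B_r'}\sum_iu_i\,x\cdot\nabla c_i .
\]
The functions $\bw$ and $\bv$ have the same trace on $B_R'$. Testing the equations of $\bv$ and of $\bh$ with $\bw$, we therefore get
\begin{equation}\label{eq:energy}
D=\int_{\partial^+B_r^+}y^a\bw\cdot\partial_r\bw+\int_{B_r'}\bu\cdot(\bff+\bc)\qquad\text{for a.e. }r.
\end{equation}
Next, any two $L_a$-harmonic functions satisfy
\[
\div\Big(y^a\big[(\nabla h\cdot\nabla w)X-(X\cdot\nabla h)\nabla w-(X\cdot\nabla w)\nabla h\big]\Big)=(N-2s)y^a\nabla h\cdot\nabla w .
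\]
We integrate this on $B_r^+$, with $h=h_i$ and with $w$ having smooth trace on $B_R'$. Since $h_i/y^{2s}$ is smooth, only the last term has a flux through $B_r'$, and $Q_r(h_i,w)=-\int_{B_r'}c_i\,x\cdot\nabla_xw$. In particular $Q_r(\bh,\bh)=0$. We then integrate by parts on $B_r'$, and approximate $w_i$ by its mollifications in $x$, which converge uniformly and in $H^{1,a}_\loc$. For a.e. $r$ this yields
\[
Q_r(\bh,\bw)=-r\int_{\partial B_r'}\bc\cdot\bu+N\int_{B_r'}\bc\cdot\bu+S .
\]
With \eqref{eq:poho}, it follows that $Q_r(\bw,\bw)=2rP'-2NP-2S$, that is,
\begin{equation}\label{eq:pohow}
r(D-2P)'=2r\int_{\partial^+B_r^+}y^a|\partial_r\bw|^2+(N-2s)D-2NP-2S .
\end{equation}

\textbf{Step 3: monotonicity.} Let us set
\[
K:=\frac{1}{r^{N+1+2s}}\int_{\partial^+B_r^+}y^a|\bw|^2,\qquad m:=\frac1{r^{N+2s}}\int_{B_r'}\bc\cdot\bu,\qquad W:=\frac{D-2P}{r^{N+2s}}-2sK .
\]
Substituting \eqref{eq:energy} and \eqref{eq:pohow}, we obtain
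\begin{align*}
W&=\frac r2K'-m+\frac1{r^{N+2s}}\int_{B_r'}(\bu\cdot\bff-2F),\\
r^{N+1+2s}W'&=\frac2r\int_{\partial^+B_r^+}y^a|r\partial_r\bw-2s\bw|^2+4s\int_{B_r'}(F-\bu\cdot\bff)-2S .
\end{align*}
By \eqref{eq:norm} and \eqref{eq:c}, we have $|F|+|\bu\cdot\bff|\leq C\eps r^{2s}\,\bc\cdot\bu$ in $B_r'$. Since $u_i\geq0$, \eqref{eq:c} also gives $|S|\leq Cr(R-r)^{-1}\int_{B_r'}\bc\cdot\bu$. Hence, for small $\eps$,
\[
\Big|W-\frac r2K'+m\Big|\leq\frac m2,\qquad W'\geq-C\Big(\eps r^{2s-1}+\frac1{R-r}\Big)m .
\]
Now $K$ is bounded, because $0\leq w_i\leq C_0|X|^{2s}$, and $m(0^+)=0$. Consequently $\limsup_{r\to0}W\geq0$: otherwise $rK'\leq-c<0$ near $0$, and $K$ would be unbounded. Integrating the inequality for $W'$, we conclude that
\begin{equation}\label{eq:gronwall}
m(r)\leq rK'(r)+C_1\int_0^r\Big(\eps\tau^{2s-1}+\frac1{R-\tau}\Big)m(\tau)\de\tau\qquad\text{for a.e. }r\in(0,R).
\end{equation}

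\textbf{Step 4: absorption.} Let $p(r):=r^{s-1}(R-r)^\ell$ with $\ell\geq2$. Since $c_i\leq C(R-|x|)^{-2s}$, the integral $\int_0^Rmp$ is finite. Moreover
\[
\Big(\eps\tau^{2s-1}+\frac1{R-\tau}\Big)\int_\tau^Rp\leq\Big(\frac\eps s+\frac1{\ell+1}\Big)p(\tau).
\]
We fix $\ell$ large and take $\eps$ small, so that $C_1(\eps/s+1/(\ell+1))\leq1/2$. We multiply \eqref{eq:gronwall} by $p$ and integrate. Since $rp$ vanishes at both endpoints and increases on $(0,sR/(\ell+s))$, we get
\[
\frac12\int_0^Rmp\leq-\int_0^RK\,(rp)'\leq C\int_{sR/(\ell+s)}^RK\leq C\int_{B_1^+}y^a|\bw|^2 .
\]
By \eqref{eq:c}, the left hand side is at least $c(R-\bar r)^{\ell+1}\int_{B'_{\bar r}}|\bu|$. The lemma follows from \eqref{eq:young}, letting $\chi$ decrease to the characteristic function of $\overline{B_R'}$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prp:degenerate}]
Let $M(r):=\int_{B_r'}|\bu|$. By Lemma \ref{lem:compact}, the $\C^{0,\alpha_0}(B_1')$ norm of $\bu$ is bounded independently of $\eps$. Hence $\sup_{B_R'}|\bu|\leq CM(R)^\kappa$ for $R\in[1/2,1]$, with $\kappa=\alpha_0/(N+\alpha_0)$. For $M_j:=M(2^{-1}+2^{-j-1})$, Lemma \ref{lem:key} gives
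\[
M_{j+1}\leq C\,2^{j(\ell+1)}M_j^{1+\kappa},\qquad M_0\leq C\eps .
\]
If $\eps$ is small, then $M_j\to0$, that is, $\bu\equiv0$ in $B'_{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ucp}]
Since $\gamma\leq2s$ is upper semicontinuous, the set $\{\gamma=2s\}$ is relatively closed. By Proposition \ref{prp:degenerate} and Lemma \ref{lem:cones} it coincides with the interior of $\Z$, so it is also open. As $\bu\not\equiv0$, we conclude that
\begin{equation}\label{eq:less}
\gamma(x_0)<2s\qquad\text{for every }x_0\in B_1'.
\end{equation}
Thus every blow up has nontrivial trace. By compactness, $\sup_{B_r'(x_0)}|\bu|^2\geq cH(x_0,r)$ for small $r$. By \eqref{eq:logH}, the first assertion holds for any $\gamma\in(\gamma(x_0),2s)$. At a Lebesgue density point of $\Z$ the blow ups would have zero trace, so $\Z$ is negligible.
\end{proof}

\section{Classification of blow up profiles}\label{sec:blowup}

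Here we show that a component which is invisible in a blow up has zero trace nearby. We then deduce that every blow up at a nodal point has at least two components. Both facts rest on \eqref{eq:less}: a small component decays like $y^{2s}$, hence faster than the whole vector. Let $q_j:=H_j/H$.

\begin{lemma}\label{lem:decay}
For every $\bar\gamma<2s$ there exist $r_*,\delta\in(0,1/2)$ with the following property. If $\bv\in\G_\beta(4,\delta)$ is nontrivial, $\beta\leq\infty$, and
\[
\beta H(0,1)\geq1/\delta,\qquad\Nf(0,1)\leq\bar\gamma,\qquad q_j(0,1)\leq\delta,
\]
then $q_j(0,r_*)\leq\frac12q_j(0,1)$.
\end{lemma}

\begin{proof}
For a fixed $r_*$, let $\bv_n$ be counterexamples with $\delta_n\to0$, normalized by $H_n(0,1)=1$. A subsequence converges to some $\bv\in\G_\infty(4,0)$ with $v_j\equiv0$ and $\Nf(0,1)\leq\bar\gamma$. Hence $H(0,r_*)\geq r_*^{2\bar\gamma}$. Moreover $\bu\not\equiv0$, so that $\bu\neq0$ a.e. by Theorem \ref{thm:ucp}.

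By Lemma \ref{lem:doubling}, the functions $\tilde v_n:=v_{j,n}/\sqrt{H_{j,n}(0,1)}$ are bounded in $B_3^+$ by a universal constant. The Caccioppoli inequality gives
\[
\int_{B_2^+}y^a|\nabla\tilde v_n|^2\leq C,\qquad\int_{B_2'}\tilde v_n^2\sum_{i\neq j}u_{i,n}^2\leq\frac C{\beta_n}.
\]
So a weak limit $\tilde v$ is $L_a$-harmonic and has zero trace. By (E1), $\tilde v\leq Cy^{2s}$ in $B_1^+$. Along a subsequence, therefore,
\[
\limsup_n\frac{q_{j,n}(0,r_*)}{q_{j,n}(0,1)}\leq Cr_*^{4s-2\bar\gamma},
\]
with $C$ universal. This is a contradiction if $r_*$ was chosen small.
\end{proof}

\begin{corollary}\label{cor:clean}
Let $\bw$ be a homogeneous entire profile of degree $\gamma<2s$, with $w_j\equiv0$. Let $\bv_n\in\G_{\beta_n}(8,L_n)$ converge to $\bw$, with $L_n\to0$ and $\beta_n\to\infty$. Then $u_{j,n}\leq o(1)|\bu_n|$ uniformly in $B_3'$. In particular, if $\beta_n=\infty$, then $u_{j,n}\equiv0$ in $B_3'$ for large $n$.
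\end{corollary}

\begin{proof}
Fix $\bar\gamma\in(\gamma,2s)$. By Lemma \ref{lem:cones} and Theorem \ref{thm:almgren}, for large $n$ we have $\Nf_n(x,r)\leq\bar\gamma$ for all $x\in B_3'$ and $r\leq1$. Also $q_{j,n}(x,1)\to0$ uniformly. We apply Lemma \ref{lem:decay} around $x$ at the radii $r=r_*^m$, $m=0,1,\dots$, as long as $\beta_nr^{2s}H_n(x,r)\geq1/\delta$.

If $\beta_n=\infty$ the process never stops, so that $q_{j,n}(x,r_*^m)\to0$ and $u_{j,n}(x)=0$. Otherwise it stops at a radius $r$ with $q_{j,n}(x,r)\leq q_{j,n}(x,1)$. At that scale the components of $(\bv_n)_{x,r}$ solve $\dn v=Vv$ in $B_3'$, with $|V|\leq C/\delta$. By the Harnack inequality, $u_{i,n}(x)^2$ is comparable with $H_{i,n}(x,r)$ for every $i$, and the claim follows.
\end{proof}

\begin{proposition}[No self-segregation]\label{prp:two}
A homogeneous entire profile of degree $\gamma\in(0,2s)$ has at least two nontrivial components.
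\end{proposition}

\begin{proof}
Suppose that only $w_1$ is nontrivial, and approximate $\bw$ by solutions $\bv_n$ with finite $\beta_n$. By Corollary \ref{cor:clean}, $u_{j,n}\leq u_{1,n}$ in $B_3'$ for all $j$ and large $n$. Hence
\[
\mu_{1,n}=\beta_n\sum_{j\geq2}a_{1j}u_{1,n}u_{j,n}^2\leq\beta_n\sum_{j\geq2}a_{j1}u_{j,n}u_{1,n}^2\leq\sum_{j\geq2}\mu_{j,n}.
\]
The right hand side tends to $0$ as a distribution, because $v_{j,n}\to0$ in $H^{1,a}_\loc$. Thus $\dn w_1=0$ in $B_3'$. Since $w_1(0)=0$, the Harnack inequality gives $w_1\equiv0$, a contradiction.
\end{proof}

The model of a regular point is built from
\[
U(t,y):=\Big(\frac{\rho+t}2\Big)^s=\rho^s\cos^{2s}\frac\theta2 .
\]
This function is $L_a$-harmonic. On $\{y=0\}$, it vanishes for $t\leq0$ and $\dn U=0$ for $t>0$. For $y>0$ it satisfies
\begin{equation}\label{eq:U}
U_t=sU/\rho,\qquad U_y>0,\qquad U(t,y)\,U(-t,y)=(y/2)^{2s}.
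\end{equation}
We set $\sigma_1:=1$, $\sigma_2:=-1$, $U_i(X):=U(\sigma_it,y)$ and $\bU:=(U_1,U_2,0,\dots,0)$.

\begin{lemma}\label{lem:half}
Let $\bw$ be a homogeneous entire profile of degree $\gamma\in(0,2s)$, with $w_1(x,0)>0$ for $t>0$. Then, up to relabelling $w_2,\dots,w_k$, it is a multiple of $\bU$.
\end{lemma}

\begin{proof}
On $\partial^+B_1^+$, each nontrivial $w_i$ has Rayleigh quotient (with weight $y^a$) equal to $\gamma(\gamma+N-2s)$. Among the functions whose trace vanishes on $\{\sigma_it\leq0\}$, this quotient has minimum $s(N-s)$. The minimum is attained only by the multiples of the positive eigenfunction $U_i$ (cf. \cite[Section 2]{tvz2}).

We test the equation of $w_1$ on the hemisphere with $\phi^2/w_1$, where $\phi=(U_1-\eps)^+$. This shows that the quotient of $\phi$ is at least $\gamma(\gamma+N-2s)$. Letting $\eps\to0$ gives $\gamma\leq s$.

By Proposition \ref{prp:two} another component, say $w_2$, is nontrivial, and its trace vanishes for $t\geq0$. Hence $\gamma=s$ and $w_2=A_2U_2$. Then the trace of $w_1$ vanishes for $t\leq0$, so $w_1=A_1U_1$. The other components vanish by Lemma \ref{lem:cones}.

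Finally we use \eqref{eq:dv} with $\xi=\chi e_N$. The field $y^a(|\nabla\bw|^2e_N-2\sum_i\partial_tw_i\nabla w_i)$ is divergence free away from $\Sigma$, and has no flux through $\{y=0\}\setminus\Sigma$. Its flux through a cylinder $\{\rho=\text{const}\}$, per unit measure of $\Sigma$, is
\[
(A_2^2-A_1^2)\,s^2\int_0^\pi\sin^a\theta\,\cos^{4s-2}\frac\theta2\de\theta .
\]
By \eqref{eq:dv} this flux vanishes, so $A_1=A_2$.
\end{proof}

\begin{definition}
A point of $\Z$ belongs to $\Reg$ if one of its blow ups is a multiple of $\bU$, up to a rotation of $\R^N$ and a relabelling. We set $\Sing:=\Z\setminus\Reg$.
\end{definition}

We close the section with a one-sided form of the reflection law.

\begin{lemma}\label{lem:visc}
Let $\bv\in\G_\infty(1,L)$, with $0\in\Z$ and $u_j\equiv0$ for $j\geq3$. Suppose that, for some $A_1,A_2>0$,
\[
v_1\geq A_1U_1-o(|X|^s),\qquad v_2\leq A_2U_2+o(|X|^s)\qquad\text{as }X\to0 .
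\]
Then $A_1\leq A_2$.
\end{lemma}

\begin{proof}
We have $H(0,r)\geq cr^{2s}$, so $\gamma(0)\leq s$. Take a blow up $\bw$ along radii such that $r_n^s/\sqrt{H(0,r_n)}\to\ell\in[0,\infty)$. Then $w_1\geq\ell A_1U_1$ and $w_2\leq\ell A_2U_2$, while $w_j\equiv0$ for $j\geq3$ by Lemma \ref{lem:cones}. Proposition \ref{prp:two} forces $\ell>0$. By Lemma \ref{lem:half}, $\bw=A\bU$, and thus $\ell A_1\leq A\leq\ell A_2$.
\end{proof}

\section{$\C^{1,s}$ regularity of flat free boundaries}\label{sec:flat}

For $y>0$, the map $t\mapsto U(t,y)$ is an increasing bijection of $\R$ onto $(0,\infty)$. Hence, when $v_1,v_2>0$, we can define $\tau_i=\tau_i[\bv]$ in $\{y>0\}$ by
\[
v_i(X)=U(\sigma_i\tau_i(X),y),\qquad i=1,2 .
\]
We say that $\bv$ is \emph{$\eps$-flat in the direction $e$} if $|\tau_i-x\cdot e|\leq\eps$ in $B_1^+$ for $i=1,2$, and $u_j\equiv0$ in $B_1'$ for $j\geq3$. The effect of a multiplication on $\tau_i$ is given by
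\begin{equation}\label{eq:mult}
\exp(sb)\,U(t,y)=U(t\cosh b+\rho\sinh b,y).
\end{equation}
The aim of this section is the following result.

\begin{proposition}\label{prp:epsreg}
For every small $\eps>0$ there exists $\delta>0$ with the following property. Let $\bv\in\G_\infty(1/\delta,\delta)$ satisfy $|\bv-\bU|\leq\delta$. Then $u_j\equiv0$ in $B_2'$ for $j\geq3$. For every $z\in\Z\cap B_1'$ there exist $A(z)>0$ and a unit vector $e(z)\in\R^N$ such that
\begin{equation}\label{eq:expansion}
\big|\tau_i[\bv/A(z)](X)-(x-z)\cdot e(z)\big|\leq C\eps|X-z|^{1+s}\qquad\text{in }B_1^+(z),\quad i=1,2 .
\end{equation}
In $B'_{1/2}$ we have $\Z=\Reg=\{t=\varphi(x')\}$, with $u_1>0$ above the graph and $u_2>0$ below it. The $\C^{0,s}$ norms of $\varphi$, $\nabla\varphi$, $A-1$ and $e-e_N$ are at most $C\eps$.
\end{proposition}

The linearized problem involves the weight $\omega:=c\,y^aU_t^2$. By \eqref{eq:U} we can choose the constant $c$ so that
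\[
\omega\de X=\de x'\de\rho\de\m(\theta),\qquad \de\m=c'\sin^a\theta\,\cos^{4s}\frac\theta2\de\theta,\qquad\m([0,\pi])=1 .
\]
Away from $\Sigma$, up to smooth positive factors, $\omega$ equals $y^a$ near $\{y=0,\,t>0\}$ and $y^{2-a}$ near $\{y=0,\,t<0\}$. Therefore (E1) applies, in scale invariant form, inside the sets
\[
\W_{z',\delta}:=\{|x'-z'|<2\delta,\ \delta/4<\rho<4\delta,\ y>0\}.
\]
We write $\bar\psi(x',\rho):=\int\psi\de\m$ and $\psi^\perp:=\psi-\bar\psi$. In the variable $\varsigma=\cos\theta$, the measure $\m$ has the Jacobi density $c(1-\varsigma)^{-s}(1+\varsigma)^s$. The corresponding eigenvalues are $j(j+1)$, $j\geq0$, whence
\begin{equation}\label{eq:gap}
\int(\partial_\theta\psi)^2\de\m\geq2\int(\psi^\perp)^2\de\m .
\end{equation}

\begin{lemma}\label{lem:linear}
Let $|\psi|\leq1$ be smooth up to $B_1'\setminus\Sigma$, and solve $\div(\omega\nabla\psi)=0$ in $B_1^+$ with the natural condition on $B_1'\setminus\Sigma$. Then $\bar\psi$ is harmonic in the variables $(x',\rho)$ for $\rho>0$, and $|\psi^\perp|\leq C\rho^2$ in $B^+_{3/4}$.
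\end{lemma}

\begin{proof}
The first assertion follows by integrating the equation in $\theta$. Let $n(x',\rho):=\|\psi^\perp\|_{L^2(\m)}$. By \eqref{eq:gap}, $\Delta_{x',\rho}\,n\geq2n/\rho^2$ where $n>0$. Thus $n/\rho^2$ is a subsolution of $\Delta_{x',\rho}+\frac4\rho\partial_\rho$. In other words it is subharmonic in the unit ball of $\R^{N-1}\times\R^5$ away from $\R^{N-1}\times\{0\}$, where $\rho$ is the radius in $\R^5$. Since $n/\rho^2\leq\rho^{-2}=o(\rho^{-3})$, the singularity is removable. The mean value inequality gives $n\leq C\rho^2$ in $B_{7/8}$. As $\psi^\perp$ solves the same equation as $\psi$, (E1) turns this into the pointwise bound.
\end{proof}

\begin{lemma}[Improvement of flatness]\label{lem:iof}
There exist $r_*,\eps_0\in(0,1)$ with the following property. Let $\eps\leq\eps_0$, and let $\bv\in\G_\infty(1,\eps^2)$ be $\eps$-flat in the direction $e_N$, with $0\in\Z$. Then $\bv(r_*\cdot)/(Ar_*^s)$ is $r_*^s\eps$-flat in the direction $e$, for some $A$, $e$ with $|A-1|+|e-e_N|\leq C\eps$.
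\end{lemma}

\begin{proof}
Consider any sequence $\bv_n$ satisfying the assumptions with $\eps=\eps_n\to0$. It is enough to prove the conclusion along a subsequence, with universal $r_*$ and $C$. Let $\psi_{i,n}:=(\tau_i[\bv_n]-t)/\eps\in[-1,1]$.

\textbf{Step 1: the limit away from $\Sigma$.} Locally away from $\Sigma$ we have
\[
(v_{i,n}-U_i)/\eps=(1+O(\eps))\,\psi_{i,n}\,\partial_tU_i .
\]
These functions are $L_a$-harmonic. Their trace vanishes for $\sigma_it<-\eps$, and their conormal derivative is $O(\eps)$ for $\sigma_it>\eps$. By (E1) and (E2), along a subsequence $\psi_{i,n}\to\psi_i$ locally uniformly away from $\Sigma$. Both $\psi_i\partial_tU_i$ and $\partial_tU_i$ solve the homogeneous mixed problem. So Lemma \ref{lem:linear} applies to $\psi_1$ and to $\psi_2(x',-t,y)$, and
\begin{equation}\label{eq:gi}
\psi_i=g_i(x',\rho)+O(\rho^2)\quad\text{in }B^+_{3/4},\qquad g_i\text{ harmonic for }\rho>0 .
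\end{equation}
On $B'_{3/4}$ define $g(x',t):=g_1(x',t)$ for $t>0$, and $g(x',t):=g_2(x',-t)$ for $t<0$. Let $g_*$ and $g^*$ be equal to $g$ outside $\Sigma$. For $z\in\Sigma$ let
\[
g_*(z):=\min_i\liminf_{n\to\infty,\ X\to z}\psi_{i,n}(X),\qquad g^*(z):=\max_i\limsup_{n\to\infty,\ X\to z}\psi_{i,n}(X).
\]
Then $g_*\leq g^*$, $g_*$ is lower semicontinuous and $g^*$ is upper semicontinuous. We claim that, for $\lambda>0$, no $\C^2$ function touches $g_*-\lambda|t|$ from below at a point of $\Sigma$.

\textbf{Step 2: barriers.} Suppose that the claim fails at some point. For this step and the next we translate that point to the origin. By \eqref{eq:gi}, near $0$,
\[
\psi_i\geq g_*(0)+p\cdot x'+(b_i+\lambda/2)\rho-(\kappa-1)|X|^2,\qquad b_1+b_2=\lambda,
\]
for suitable $p$, $b_i$ and $\kappa>1$. The same bound holds for $g_*$ on $\Sigma$. Let
\[
P_i:=p\cdot x'+b_i\rho-\kappa|X|^2+\sigma_i\frac Ns\kappa\,t\rho .
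\]
If $r$ is small, then by compactness
\begin{equation}\label{eq:strict}
\psi_{i,n}-P_i\geq g_*(0)+|X|^2-o(1)\qquad\text{uniformly in }B_r^+ .
\end{equation}
Along a subsequence realizing $g_*(0)$, we also have $\min_i\inf_{B_r^+}(\psi_{i,n}-P_i)\to g_*(0)$.

Let $e$ be the unit vector parallel to $(\eps p,1)$. We define
\begin{gather*}
\Phi:=x\cdot e-\eps\kappa|X|^2,\qquad J:=1-2\eps\kappa\,x\cdot e+\eps^2\kappa^2|X|^2,\\
V_i:=\exp(\sigma_is\eps b_i)\,J^{-N/2}\,U(\sigma_i\Phi,y)\,\big(1+\sigma_i\eps^{3/2}(y/J)^{2s}\big).
\end{gather*}
Up to the constant factor, $V_i=J^{s-N/2}\,\widetilde V_i\big((X-\eps\kappa|X|^2e)/J\big)$, where
\[
\widetilde V_i=U(\sigma_ix\cdot e,y)(1+\sigma_i\eps^{3/2}y^{2s}),\qquad\sigma_iL_a\widetilde V_i=4s\eps^{3/2}U_y>0 .
\]
This transformation consists of two Kelvin transforms $w\mapsto|X|^{2s-N}w(X/|X|^2)$ and a horizontal translation, so it preserves the sign of $L_a$. Hence
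\begin{equation}\label{eq:barrier}
\sigma_iL_aV_i>0\ \text{ for }y>0,\qquad\sigma_i\dn V_i=-2s\eps^{3/2}J^{-2s}V_i\ \text{ on }\{y=0,\ \sigma_i\Phi>0\}.
\end{equation}
Let $V_i^c(X):=V_i(X+\eps ce_N)$ for $|c|\leq2$, and define $\Phi^c$ in the same way. By \eqref{eq:mult}, $\tau_i[V^c]=t+\eps(c+P_i)+o(\eps)$ uniformly in $B_r^+$.

\textbf{Step 3: sliding.} Let $c_n$ be the largest $c\in[-2,2]$ for which
\begin{equation}\label{eq:order}
V_1^c\leq v_{1,n}\quad\text{and}\quad V_2^c\geq v_{2,n}\qquad\text{in }\overline{B_r^+}.
\end{equation}
By Step 2, $c_n$ exists and tends to $g_*(0)\in[-1,1]$. We fix $n$ large and show that, near each point of $\overline{B_r^+}$, the inequalities \eqref{eq:order} persist for $c$ close to $c_n$. This contradicts the choice of $c_n$.

For $|X|\geq r/2$ this follows from \eqref{eq:strict}. In $B^+_{3r/4}$, the functions $D_i:=\sigma_i(v_{i,n}-V_i^{c_n})$ are non negative strict supersolutions. By (E3), $D_i\geq c'y^{2s}$ with $c'>0$. This settles the points with $y>0$. At a point $z$ with $y=0$ there are three cases.
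\begin{itemize}
\item If $\sigma_i\Phi^{c_n}(z)<0$, then $V_i^c/y^{2s}$ is continuous in $(X,c)$ near $(z,c_n)$. The bound $D_i\geq c'y^{2s}$ gives the $i$-th inequality.
\item If $\sigma_i\Phi^{c_n}(z)>0$, then $D_i(z)>0$. Otherwise $u_{i,n}(z)=V_i^{c_n}(z)>0$, and \eqref{eq:barrier} with $L\leq\eps^2$ would give $\dn D_i(z)>0$. This is impossible at a minimum point.
\item If $\Phi^{c_n}(z)=0$, then $u_{2,n}(z)=0$ and $\nabla\Phi^{c_n}(z)$ is a horizontal unit vector. After a rigid motion, $V_i^{c_n}=A_iU_i+o(|X|^s)$ at $z$, with $A_1/A_2=\exp(s\eps\lambda)>1$. By Lemma \ref{lem:visc}, $z$ is not a nodal point. Thus $u_{1,n}(z)>0$, which gives the first inequality. It also gives $u_{2,n}\equiv0$, and so $v_{2,n}\leq Cy^{2s}$, near $z$. The second inequality follows, since $V_2^c/y^{2s}\to\infty$ as $(X,c)\to(z,c_n)$ by \eqref{eq:U}.
\end{itemize}
The claim is proved.

\textbf{Step 4: conclusion.} By the claim, $g_*-\lambda|t|$ is superharmonic for every $\lambda>0$, and hence so is $g_*$. Exchanging the two components and changing the sign of $t$, we see that $g^*$ is subharmonic. The two functions agree a.e., so the mean value inequalities give $g^*\leq g_*$.

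Therefore $g$ extends harmonically across $\Sigma$, and $\psi_{i,n}\to\psi_i$ uniformly in $B^+_{1/2}$. The conditions $u_{1,n}(0)=0$ and $u_{2,n}(0)=0$ give $g(0)\leq0$ and $g(0)\geq0$ respectively. Let $(p,b):=\nabla g(0)$. Since $|g|\leq1$, we obtain
\[
\big|\tau_i[\bv_n]-t-\eps(p\cdot x'+\sigma_ib\rho)\big|\leq C\eps r_*^2+o(\eps)\qquad\text{in }B^+_{r_*}.
\]
By \eqref{eq:mult}, division by $A=\exp(s\eps b)$ removes the term $\eps\sigma_ib\rho$ for both $i$, up to $O(\eps^2)$. We take $e$ parallel to $(\eps p,1)$, and $r_*$ such that $Cr_*\leq r_*^s/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:epsreg}]
The first assertion follows from Corollary \ref{cor:clean}. Next we show that $|\tau_i-t|\leq\eps$ in $B_2^+$ if $\delta$ is small. Let $D$ be either $U(\sigma_it+\eps,y)-v_i$ or $v_i-U(\sigma_it-\eps,y)$. For $\sigma_it\leq-\eps/2$ the other trace is positive, so $u_i=0$. Together with $|v_i-U_i|\leq\delta$, this shows that $D\geq0$ on $B_3'$. By \eqref{eq:U}, $D\geq c\eps y^{2s}-\delta$ on $\partial^+B_3^+$. The maximum principle and (E1) give $D\geq(c\eps-C\delta)y^{2s}\geq0$ in $B_2^+$.

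Now Lemma \ref{lem:iof} can be iterated at each $z\in\Z\cap B_1'$. Indeed each step multiplies the flatness by $r_*^s$ and the constant $L$ by $r_*^{2s}$. The amplitudes and the directions converge geometrically, and \eqref{eq:expansion} follows. In particular $z\in\Reg$. Comparing the expansions at two points $z_1,z_2$, on a ball of radius $2|z_1-z_2|$, gives the H\"older bounds for $A$ and $e$.

Each line parallel to $e_N$ through $B'_{1/2}$ meets $\Z\cap B_1'$, since $u_1>0$ for $t>\eps$ and $u_2>0$ for $t<-\eps$. By \eqref{eq:expansion}, any two nodal points satisfy $|(z_2-z_1)\cdot e(z_1)|\leq C\eps|z_2-z_1|^{1+s}$. So $\Z$ is a graph with normal $e(z)$.
\end{proof}

\section{Size of the nodal and singular sets}\label{sec:size}

Proposition \ref{prp:epsreg} proves part (2) of Theorem \ref{thm:main}, and shows that $\Sing$ is relatively closed. It also shows that regular points are \emph{stable}, in the following sense. Let $\bv_n\to\bw$ in $\G_\infty(R,L)$, and let $x$ be regular for $\bw$. Then, in a fixed neighborhood of $x$ and for large $n$, the nodal set of $\bv_n$ is a $1$-Lipschitz graph made of regular points.

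\begin{proof}[Proof of Theorem \ref{thm:main}, part (1)]
By \eqref{eq:less}, the blow ups at nodal points have degree in $(0,2s)$ and nontrivial trace. If such a blow up is invariant in $N-1$ independent directions, then one of its traces is positive on a half space. By Lemma \ref{lem:half} the point is then regular. We now apply Almgren's stratification theorem \cite[Section 2]{white} to the function $\gamma$. Its hypotheses are the compactness and homogeneity of blow ups, the joint upper semicontinuity of $\gamma$, and Lemma \ref{lem:cones}(2). It states that the nodal points at which no blow up is invariant in $N-1$ independent directions form a set of dimension at most $N-2$.

Let $N=2$, and suppose that singular points $x_n\neq x_0$ converge to $x_0$. With $r_n=|x_n-x_0|$, along a subsequence $\bv_{x_0,r_n}\to\bw$ and $(x_n-x_0)/r_n\to\bar x$, a nodal point of $\bw$. The singular set of $\bw$ is a cone of dimension $0$, so $\bar x$ is regular. This contradicts stability.
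\end{proof}

The next proof uses the covering scheme of \cite{hhl}.

\begin{proposition}\label{prp:measure}
If $\bu\not\equiv0$, then $\mathcal H^{N-1}(K)<\infty$ for every compact set $K\subset\Z$.
\end{proposition}

\begin{proof}
By \eqref{eq:less}, Theorem \ref{thm:almgren} and compactness, there exists $\bar\gamma<2s$ such that $\Nf(x,r)\leq\bar\gamma$ for all $x\in K$ and small $r$. We claim that there exist $C$ and $r_0$ with the following property. For $x\in K$ and $r\leq r_0$, the set $\Z\cap B_r'(x)$ is covered by a set of $\mathcal H^{N-1}$ measure at most $Cr^{N-1}$, and by finitely many balls whose radii satisfy $\sum_j(2r_j)^{N-1}\leq r^{N-1}/2$.

Otherwise, take counterexamples with $C=n$ and $r_n\to0$. A subsequence of $\bv_{x_n,r_n}$ converges to an entire profile $\bw$ with $\Nf_\bw(0,1)\leq\bar\gamma$, hence with nontrivial trace. By part (1), the singular points of $\bw$ in $\overline{B_1'}$ are covered by finitely many open balls with $\sum_j(2r_j)^{N-1}\leq1/2$. The nodal points left uncovered form a compact set of regular points. By stability and uniform convergence, the nodal sets of $\bv_{x_n,r_n}$ in $B_1'$ have bounded measure outside those balls. This contradiction proves the claim.

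We keep the balls which meet $K$, recenter them on $K$ by doubling the radii, and iterate. After $m$ steps, $K\cap B_r'(x)$ is covered by a set of measure at most $2Cr^{N-1}$, which increases with $m$, and by balls with $\sum_jr_j^{N-1}\leq2^{-m}r^{N-1}$. It remains to let $m\to\infty$.
\end{proof}

\begin{remark}\label{rem:example}
The following example uses dihedral symmetry, as in \cite{tv}. Let $k=2$, $a_{12}=1$ and $f_i\equiv0$. Take $m\geq2$ hyperplanes through $\{x_1=x_2=0\}$, at equal angles. Minimize $\int y^a|\nabla\bv|^2+\beta\int u_1^2u_2^2$ among the pairs which equal $(y^{2s},y^{2s})$ on $\partial^+B_1^+$ and whose components are exchanged by each of the $m$ reflections. By symmetric criticality we obtain solutions of $(P)_\beta$, with $y^{2s}\leq v_i\leq1$.

Adding small positive bumps to $y^{2s}$ in alternate sectors lowers the energy at first order, independently of $\beta$. So the limit has $\bu\not\equiv0$. On the hyperplanes $u_1=u_2$, hence they lie in $\Z$. It follows that $\dim\Sing=N-2$. Moreover $\mathcal H^{N-1}(\Z\cap B'_{1/2})\geq cm$, although the size and the frequency of $\bv$ are bounded independently of $m$.
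\end{remark}

\section{Analyticity of the regular part}\label{sec:analytic}

It remains to prove part (3) of Theorem \ref{thm:main}. Let $f_1,f_2\in\C^2$ and $0\in\Reg$. We normalize so that $A(0)=1$ and $e(0)=e_N$. Then we replace $\bv$ by $r^{-s}\bv(r\,\cdot)$, and write $o(1)$ for quantities which vanish as $r\to0$. The conclusions of Proposition \ref{prp:epsreg} then hold on any fixed ball, with $\eps=o(1)$.

Let $w_i(X):=v_i(x',\sigma_it,y)$ and $V_i(t,y):=w_i(0,t,y)$. On $\D:=\{|x'|<1,\ \rho<1,\ y>0\}$ we define $\eta_i$ and $k_i$ by
\[
w_i\big(x',t+\eta_i(X),y\big)=V_i(t,y),\qquad k_i:=(\partial_tV_i/U_t)^2 .
\]
The reference function $V_i$ is a slice of the solution itself. This choice will remove the reaction terms from the equations. For $h\in\R^{N-1}$ let $\delta_hY:=Y(\cdot+h)-Y$, and set
\[
|Y|_\alpha:=\sup|Y|+\sup_{|X-X'|\leq\rho(X)/2}\rho(X)^\alpha\frac{|Y(X)-Y(X')|}{|X-X'|^\alpha},\qquad
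\|Y\|_\alpha:=|Y|_\alpha+\sup_{h\neq0}\frac{|\delta_hY|_\alpha}{|h|^\alpha}.
\]
The functions with finite $\|\cdot\|_\alpha$ form a Banach algebra.

\begin{lemma}\label{lem:hodo}
The functions $\eta_i$ are well defined and Lipschitz continuous, and $\eta_i=\sigma_i\varphi$ on $\Sigma$. Locally near $\{y=0,\,t>0\}$ we have $\partial_y\eta_i=O(y)$. There exists $\bar\alpha\in(0,s)$ such that $|\nabla\eta_i|_{\bar\alpha}+|k_i|_{\bar\alpha}\leq C$ and
\begin{equation}\label{eq:frozen}
\big|\nabla\eta_i-\sigma_i\nabla\varphi(x')-c_1(x')e_N-c_2(x')\nabla\rho\big|+|k_i-1|\leq o(1)\rho^{\bar\alpha}.
\end{equation}
Here $c_1,c_2$ do not depend on $i$, and their $\C^{0,s}$ norms are $o(1)$.
\end{lemma}

\begin{proof}
Let $i=1$. For $z=(z',\varphi(z'))$ with $|z'|<1$, and $0<\delta<3$, consider $w=w^{z,\delta}:=\delta^{-s}w_1(z+\delta\,\cdot)$ on a neighborhood of $\overline{\W_{0,1}}$. By \eqref{eq:expansion},
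\begin{equation}\label{eq:close}
w=A(z)\,U\big(x\cdot e(z)+o(1)\delta^s,y\big).
\end{equation}
Its trace $u$ vanishes for $t<0$, while $\dn w=f(u)$ for $t>0$. The function $f=\delta^sf_1(\delta^s\cdot)$ does not depend on $z$, and its $\C^2$ norm on bounded sets is $o(1)\delta^{2s}$. We define $\hat w$ separately on two overlapping regions:
\[
\hat w=\frac w{y^{2s}}\quad\text{on }\{t<y\},\qquad\hat w-\frac{y^{2s}}{2s}f(\hat w)=w\quad\text{on }\{t>-y\}.
\]
We claim that in both cases $\hat w$ is bounded in $\C^{1,\bar\alpha}$, for some $\bar\alpha>0$. In the first region this is (E1). In the second, (E2) applied to first and second difference quotients shows that $w$, $\nabla_xw$ and $D_x^2w$ are H\"older continuous. Let $\mathsf h$ stand for any function with bounded H\"older norm. From $y^aw_y=-f(u)-\int_0^y\tau^a\Delta_xw\de\tau$ we get
\[
w_y=-y^{-a}f(u)+y\,\mathsf h,\qquad w=u-\frac{y^{2s}}{2s}f(u)+y^2\,\mathsf h .
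\]
Hence $\hat w=u+y^2\,\mathsf h$. With $\Gamma:=1-y^{2s}f'(\hat w)/(2s)$, it follows that
\[
\Gamma\,\nabla_x\hat w=\nabla_xw,\qquad\Gamma\,\hat w_y=w_y+y^{-a}f(\hat w)=y\,\mathsf h .
\]
This proves the claim, and also that $\hat w_y=O(y)$ in the second region.

We now interpolate with \eqref{eq:close}, decreasing $\bar\alpha$ if needed. In the second region, $\hat w$ is within $o(1)\delta^{\bar\alpha}$ in $\C^1$ of $A(z)U(x\cdot e(z),y)$. In the first, the same holds with this function divided by $y^{2s}$. Thus $\partial_t\hat w\geq c>0$, and $\eta_1$ is well defined. Taking $z=0$ gives the assertions on $k_1$.

The function $\tilde\eta:=(\eta_1(z'+\delta\,\cdot)-\varphi(z'))/\delta$ solves
\[
\hat w^{z,\delta}(x',t+\tilde\eta,y)=\hat w^{0,\delta}(0,t,y).
\]
We apply the implicit function theorem on $\{|x'|<1,\ 1/2\leq\rho\leq2\}$. It shows that $\tilde\eta$ is bounded in $\C^{1,\bar\alpha}$, and that $\tilde\eta_y=O(y)$ for $t>0$. It also shows that $\tilde\eta$ is within $o(1)\delta^{\bar\alpha}$ in $\C^1$ of the solution $\eta^z$ of
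\[
A(z)\,U\big((x+\eta^ze_N)\cdot e(z),y\big)=U(t,y).
\]
Write $A(z)=\exp(sb)$. By \eqref{eq:mult},
\[
\eta^z=\nabla\varphi(z')\cdot x'+c_1t+c_2\rho,\qquad c_1=\frac{\cosh b}{e(z)\cdot e_N}-1,\qquad c_2=-\frac{\sinh b}{e(z)\cdot e_N}.
\]
This proves the lemma for $i=1$. For $i=2$ only the sign of $\varphi$ changes, since both components have the same amplitude $A(z)$.
\end{proof}

The lemma implies $|\delta_h\nabla\eta_i|\leq C|h|^{\bar\alpha/2}$: use the bound on $|\nabla\eta_i|_{\bar\alpha}$ where $\rho\geq2|h|^{1/2}$, and \eqref{eq:frozen} elsewhere. We fix $\alpha:=\bar\alpha/8$. By interpolation,
\begin{equation}\label{eq:interp}
|Y|_{\bar\alpha}\leq C\ \text{ and }\ |\delta_hY|\leq C|h|^{\bar\alpha/2}\quad\Longrightarrow\quad\|Y\|_\alpha\leq C'(\sup|Y|)^{5/8}.
\end{equation}
In particular $\|\nabla\eta_i\|_\alpha+\|k_i-1\|_\alpha=o(1)$.

We call \emph{test pair} a pair $\zeta=(\zeta_1,\zeta_2)$ of compactly supported Lipschitz functions on $\overline{\R^{N+1}_+}$ such that $\zeta_1+\zeta_2=0$ on $\Sigma$. Let
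\[
\mathcal A(p):=\frac12\nabla_p\frac{|p|^2}{1+p\cdot e_N}=p+O(|p|^2),\qquad p\in\R^{N+1}.
\]

\begin{lemma}\label{lem:weak}
Let $\zeta$ be a test pair supported in $\{|x'|<1,\,\rho<1\}$, such that $\int\zeta_i\de x'=0$ for all $i$ and $(t,y)$. Then
\[
\sum_i\int\omega\,k_i\,\mathcal A(\nabla\eta_i)\cdot\nabla\zeta_i=0 .
\]
\end{lemma}

\begin{proof}
We drop the index $i$. The change of variables $X\mapsto X+\eta e_N$ turns the energy density $y^a|\nabla w|^2$ into
\[
y^a\Big[V_t^2\frac{|\nabla\eta|^2}{1+\eta_t}+|\nabla V|^2+(V_y^2-V_t^2)\eta_t-2V_tV_y\eta_y\Big].
\]
Since $L_aw=0$, the function $\eta$ solves the corresponding Euler-Lagrange equation in $\{y>0\}$. All terms except the first are affine in $\nabla\eta$, with coefficients independent of $x'$. Hence $\div(\omega k\mathcal A(\nabla\eta))$ is independent of $x'$.

We integrate by parts on $\{\rho>\delta,\ y>\delta'\}$. The volume term vanishes, because $\zeta_i$ has zero mean in $x'$. The flux through $\{y=\delta'\}$ vanishes as $\delta'\to0$, because $\omega\eta_y\to0$ on both sides of $\Sigma$. By \eqref{eq:frozen}, as $\delta\to0$ the flux through $\{\rho=\delta\}$ tends to $\int_\Sigma\zeta_i\,j\de x'$. Here $j$ depends only on $|\nabla\varphi|^2$, $c_1$ and $c_2$, so it is the same for $i=1,2$. The two limits cancel.
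\end{proof}

Let $\mathcal X$ be the Banach space of test pairs $\xi$ supported in $\frac12\overline{\D}$, with norm $\|\nabla\xi\|_\alpha$. Let $\mathcal Y$ be the space of the functionals
\[
\zeta\mapsto\sum_i\int\omega\,(Y_i\cdot\nabla\zeta_i+Y_i^0\zeta_i)
\]
on test pairs, where $Y_i$ and $Y_i^0$ are supported in $\frac12\overline{\D}$. It is a Banach space with the quotient norm induced by $\|Y\|_\alpha+\|Y^0\|_\alpha$. We denote by $T_0\xi\in\mathcal Y$ the functional with $Y_i=\nabla\xi_i$ and $Y_i^0=0$.

\begin{lemma}\label{lem:apriori}
For every $\xi\in\mathcal X$ we have $\|\xi\|_{\mathcal X}\leq C\|T_0\xi\|_{\mathcal Y}$.
\end{lemma}

\begin{proof}
Let $T_0\xi$ be represented by $(Y,Y^0)$, with $\|Y\|_\alpha+\|Y^0\|_\alpha\leq1$.

\emph{The angular mean.} Let $g(x',t):=\bar\xi_1(x',t)$ for $t\geq0$, and $g(x',t):=-\bar\xi_2(x',-t)$ for $t\leq0$. Using test pairs independent of $\theta$, we find $\Delta g=\div Z-Z^0$ in $\R^N$. Here $Z$ and $Z^0$ are bounded, $\alpha$-H\"older continuous in $x'$, and supported in a fixed ball. For $j<N$,
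\[
\Delta\partial_jg=\div\partial_jZ-\partial_jZ^0,\qquad\Delta(\partial_Ng-Z_N)=\sum_{j<N}\partial_j(\partial_NZ_j-\partial_jZ_N)-\partial_NZ^0 .
\]
For $j<N$, the distribution $\partial_jZ$ is bounded in the Besov space $B^{\alpha-1}_{\infty,\infty}$. Indeed, the $j$-th derivative of a Littlewood-Paley kernel has zero integral on the lines parallel to $e_j$. So both right hand sides are bounded in $B^{\alpha-2}_{\infty,\infty}$. The compactly supported functions $\partial_jg$ and $\partial_Ng-Z_N$ are then bounded in $\C^{0,\alpha}$. This is a partial Schauder estimate in the sense of \cite{dk}, and it gives
\begin{equation}\label{eq:mean}
|\nabla g|\leq C,\qquad|\delta_h\nabla g|\leq C|h|^\alpha .
\end{equation}

\emph{The oscillating part.} Fix $z'$ and $\delta\in(0,1]$. With $\tilde\rho:=\rho+\delta$, let
\[
\Lambda:=\tilde\rho^{\,5/2}\big(|x'-z'|^2+\tilde\rho^2\big)^{-(N+3)/2}.
\]
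This is a Kelvin transform of $\tilde\rho^{\,5/2}$ in $\R^N$, so $\Delta_{x',\rho}\Lambda=\frac{15}4\Lambda/\tilde\rho^2$. Moreover $|\nabla\Lambda|\leq C\Lambda/\rho$ and $\int\omega\Lambda=C\delta^{-1/2}$. We test with $\zeta_i=\Lambda\xi_i^\perp$, which vanishes on $\Sigma$, taking the other component equal to zero. By \eqref{eq:gap},
\[
\int\omega\nabla\xi_i\cdot\nabla\zeta_i\geq\int\omega\Lambda\Big(|\nabla\xi_i^\perp|^2-\frac{15}8\frac{(\xi_i^\perp)^2}{\rho^2}\Big)\geq\frac1{16}\int\omega\Lambda|\nabla\xi_i^\perp|^2 .
\]
The Cauchy-Schwarz inequality and \eqref{eq:gap} now give
\[
\int\omega\Lambda\,(\xi_i^\perp/\rho)^2\leq C\delta^{-1/2}\sup(|Y|+|Y^0|)^2 .
\]
On $\W_{z',\delta}$ we have $\Lambda\geq c\delta^{-N-1/2}$. Hence the $\omega$-average of $(\xi_i^\perp/\delta)^2$ on that set is at most $C\sup(|Y|+|Y^0|)^2$.

\emph{Conclusion.} We apply (E1) to $\xi_i-\bar\xi_i(z',0)$ in each $\W_{z',\delta}$, and obtain
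\[
|\nabla\xi|_\alpha\leq C\big(\sup|\nabla g|+|Y|_\alpha+|Y^0|_\alpha\big).
\]
The problem is invariant under translations in $x'$, so the same estimate holds for $\delta_h\xi$. With \eqref{eq:mean}, this proves the lemma.
\end{proof}

We do not need $T_0$ to be surjective, thanks to the following form of the method of majorants.

\begin{lemma}\label{lem:majorant}
Let $\mathcal F$ be a real analytic map from a neighborhood of $(0,0)\in\R^d\times\mathcal X$ to $\mathcal Y$. Suppose that $T:=D_\xi\mathcal F(0,0)$ satisfies $\|\xi\|\leq C\|T\xi\|$. If $\mathcal F(\lambda,\xi(\lambda))=0$ for all small $\lambda$, and $\xi(\lambda)\to\xi(0)=0$ as $\lambda\to0$, then $\xi(\cdot)$ is analytic near $0$.
\end{lemma}

\begin{proof}
Write the equation as $T\xi=R(\lambda,\xi)=\sum R_{pq}(\lambda^p,\xi^q)$. The sum is over $(p,q)\neq(0,0),(0,1)$, and the multilinear maps satisfy $\|R_{pq}\|\leq K^{p+q}$. The bound on $T$ shows that small solutions are unique, and that $\xi(\lambda)=O(|\lambda|)$.

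Suppose that $\xi=\sum_{j<m}\xi_j+O(|\lambda|^m)$, where $\xi_j$ is a homogeneous polynomial of degree $j$. Then $T(\xi-\sum_{j<m}\xi_j)=P_m+O(|\lambda|^{m+1})$, where $P_m$ is the part of degree $m$ of $R(\lambda,\sum_{j<m}\xi_j)$. Since $T$ has closed range, $P_m=T\xi_m$ for a homogeneous polynomial $\xi_m$. So the expansion holds to the next order.

By this recursion, $\sup_{|\lambda|=1}\|\xi_m(\lambda)\|$ is at most the $m$-th Taylor coefficient of the analytic solution $\varsigma(l)$, $\varsigma(0)=0$, of the scalar equation $\varsigma=C\sum K^{p+q}l^p\varsigma^q$. Hence $\sum_m\xi_m$ converges near $0$ to an analytic solution. By uniqueness it equals $\xi$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $\chi$ be a smooth cutoff function, equal to $1$ near the origin and supported in $\{|x'|<1/2,\ \rho<1/2\}$. For small $\lambda\in\R^{N-1}$ let
\[
\Theta(X):=X+\chi(X)\lambda,\qquad M:=D\Theta,\qquad J:=\det M=1+\lambda\cdot\nabla_{x'}\chi .
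\]
Set $\xi_i(\lambda):=\eta_i\circ\Theta-\eta_i$. The map $\Theta$ leaves $t$ and $y$ unchanged. By Lemma \ref{lem:hodo}, $\nabla\xi(\lambda)$ satisfies the assumptions of \eqref{eq:interp}, and $\sup|\nabla\xi(\lambda)|\leq C|\lambda|^{\bar\alpha/2}$. So $\xi(\lambda)\in\mathcal X$, and $\xi(\lambda)\to0$ in $\mathcal X$ as $\lambda\to0$.

For any test pair $\zeta$, the pair $(\zeta/J)\circ\Theta^{-1}-\zeta$ is admissible in Lemma \ref{lem:weak}. After a change of variables, that lemma reads $\mathcal F(\lambda,\xi(\lambda))=0$, where
\begin{gather*}
\mathcal F(\lambda,\xi)[\zeta]:=\sum_i\int\omega\Big[\big(\mathcal B_i(\lambda,\xi)-\mathcal B_i(0,0)\big)\cdot\nabla\zeta_i-\zeta_i\,\mathcal B_i(\lambda,\xi)\cdot\frac{\nabla J}J\Big],\\
\mathcal B_i(\lambda,\xi):=k_i\,M^{-1}\mathcal A\big(M^{-T}\nabla(\eta_i+\xi_i)\big).
\end{gather*}
The function $\mathcal A$ is rational, and $\nabla\eta_i$ is small in the algebra norm $\|\cdot\|_\alpha$. Hence $\mathcal F$ is analytic near $(0,0)$, with values in $\mathcal Y$. Moreover $D_\xi\mathcal F(0,0)=T_0+o(1)$ in operator norm. If the initial radius $r$ is small, this operator is bounded from below by Lemma \ref{lem:apriori}. By Lemma \ref{lem:majorant}, $\lambda\mapsto\xi(\lambda)$ is analytic. Evaluating its first component at $X=0$, we conclude that $\varphi(\lambda)=\xi_1(\lambda)(0)$ is real analytic near $0$.
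\end{proof}

\begin{thebibliography}{99}

\bibitem{ang} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem{bp} G. Barles, B. Perthame, \emph{Discontinuous solutions of deterministic optimal stopping time problems}, RAIRO Mod\'el. Math. Anal. Num\'er. 21 (1987).

\bibitem{brw} B. Barrios, X. Ros-Oton, M. Weidner, \emph{Higher regularity in nonlocal free boundary problems}, arXiv:2507.20581.

\bibitem{cabs} X. Cabr\'e, Y. Sire, \emph{Nonlinear equations for fractional Laplacians, I}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).

\bibitem{cl} L. Caffarelli, F.-H. Lin, \emph{Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries}, J. Amer. Math. Soc. 21 (2008).

\bibitem{cs} L. Caffarelli, L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

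\bibitem{ce} A. Constantin, J. Escher, \emph{Analyticity of periodic traveling free surface water waves with vorticity}, Ann. of Math. 173 (2011).

\bibitem{dwz} E. N. Dancer, K. Wang, Z. Zhang, \emph{The limit equation for the Gross-Pitaevskii equations and S. Terracini's conjecture}, J. Funct. Anal. 262 (2012).

\bibitem{dr} D. De Silva, J.-M. Roquejoffre, \emph{Regularity in a one-phase free boundary problem for the fractional Laplacian}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).

\bibitem{ds} D. De Silva, O. Savin, \emph{$C^\infty$ regularity of certain thin free boundaries}, Indiana Univ. Math. J. 64 (2015).

\bibitem{dss} D. De Silva, O. Savin, Y. Sire, \emph{A one-phase problem for the fractional Laplacian: regularity of flat free boundaries}, Bull. Inst. Math. Acad. Sin. 9 (2014).

\bibitem{dt} D. De Silva, S. Terracini, \emph{Segregated configurations involving the square root of the laplacian and their free boundaries}, Calc. Var. Partial Differential Equations 58 (2019); arXiv:1810.01932.

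\bibitem{dk} H. Dong, S. Kim, \emph{Partial Schauder estimates for second-order elliptic and parabolic equations}, Calc. Var. Partial Differential Equations 40 (2011).

\bibitem{fks} E. Fabes, C. Kenig, R. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982).

\bibitem{fs} A. Figalli, J. Serra, \emph{On the fine structure of the free boundary for the classical obstacle problem}, Invent. Math. 215 (2019).

\bibitem{hhl} Q. Han, R. Hardt, F.-H. Lin, \emph{Geometric measure of singular sets of elliptic equations}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{jlx} T. Jin, Y. Y. Li, J. Xiong, \emph{On a fractional Nirenberg problem, part I}, J. Eur. Math. Soc. 16 (2014).

\bibitem{kn} D. Kinderlehrer, L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 4 (1977).

\bibitem{krs} H. Koch, A. R\"uland, W. Shi, \emph{Higher regularity for the fractional thin obstacle problem}, New York J. Math. 25 (2019).

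\bibitem{lyu} R. Lyu, \emph{$C^\infty$ regularity for the free boundary of one-phase fractional Laplacian problem}, arXiv:2509.00609.

\bibitem{nttv} B. Noris, H. Tavares, S. Terracini, G. Verzini, \emph{Uniform H\"older bounds for nonlinear Schr\"odinger systems with strong competition}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{stv} Y. Sire, S. Terracini, S. Vita, \emph{Liouville type theorems and regularity of solutions to degenerate or singular problems part II: odd solutions}, Math. Eng. 3 (2021).

\bibitem{tt} H. Tavares, S. Terracini, \emph{Regularity of the nodal set of segregated critical configurations under a weak reflection law}, Calc. Var. Partial Differential Equations 45 (2012).

\bibitem{ttv} S. Terracini, G. Tortone, S. Vita, \emph{Higher order boundary Harnack principle via degenerate equations}, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2301.00227.

\bibitem{tvz1} S. Terracini, G. Verzini, A. Zilio, \emph{Uniform H\"older bounds for strongly competing systems involving the square root of the laplacian}, J. Eur. Math. Soc. 18 (2016); arXiv:1211.6087.

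\bibitem{tvz2} S. Terracini, G. Verzini, A. Zilio, \emph{Uniform H\"older regularity with small exponent in competition-fractional diffusion systems}, Discrete Contin. Dyn. Syst. 34 (2014); arXiv:1303.6079.

\bibitem{tv} S. Terracini, S. Vita, \emph{On the asymptotic growth of positive solutions to a nonlocal elliptic blow-up system involving strong competition}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{tz} G. Tortone, A. Zilio, \emph{Regularity results for segregated configurations involving fractional Laplacian}, Nonlinear Anal. 193 (2020); arXiv:1901.01196.

\bibitem{weiss} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999).

\bibitem{white} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).

\end{thebibliography}

\end{document}
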